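\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand\Bun{\operatorname{Bun}}
\newcommand\Hk{\operatorname{Hk}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\pr{\mathrm{pr}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
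\newcommand\fT{\mathfrak T}
\newcommand\BB{\mathbb B}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\vp{\varpi}
\newcommand\Bsm{B^{\mathrm{sm}}}

\begin{document}
\title[Hecke eigenvalues for curves over $p$-adic fields]
{Hecke eigenvalues for curves over $p$-adic fields and Brauer classes on spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and let $X$ be a curve of genus at least two over $F$.
We give a parametrization of Langlands type for the generic part of the spectrum of
Hecke operators on Schwartz half-densities on the stack of rank $n$ bundles on $X$.
The parameters are smooth spectral curves with a Brauer class satisfying a
Bohr--Sommerfeld condition. Each sufficiently large parameter defines a non-zero common
eigenvector of all Hecke operators, and its eigenvalues away from the branch points are
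given by an exact finite formula. These eigenvectors obey an exact Weyl law, and
asymptotically almost every test half-density on the stable locus is a finite linear
combination of them. There is no restriction on $p$, on $n$, or on the reduction of $X$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $F$ be a finite extension of $\QQ_p$, with ring of integers $O$, uniformizer $\vp$ and
residue field of order $q$. Fix an additive character $\psi$ of $F$ with conductor $O$.
Let $X$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over $F$.
Let $n\geq 2$ and set $d=n^2(g-1)+1$.

We denote by $\Bun$ the stack of vector bundles of rank $n$ on $X$. We fix a line bundle
$N$ of positive degree and always identify $E$ with $E\otimes N$. This only identifies
connected components with each other, and leaves finitely many of them. Let $\cS$ be the
Schwartz space of half-densities on $\Bun(F)$. For every closed point $x\in X$ and
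$1\leq k\leq n$ there is a Hecke operator $H^k_x$ on $\cS$. The definitions are recalled in
Section~\ref{S:micro}.

\subsection{The problem}
These operators originate in the paper \cite{BK1} of Braverman and Kazhdan, which
constructs Hecke algebras at the critical level for two-dimensional local fields and asks
for common eigenfunctions in the global situation. Through the work of Kontsevich
\cite{Ko} and of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} this question has grown into
the analytic Langlands correspondence. Over $\mathbb C$ the expected parameters are opers
with real monodromy. Over a non-archimedean field the problem of describing the spectrum by
Galois data is posed in \cite[\S1.2]{BK2}, without a conjectural answer; see also \cite{KO}.

The closest earlier results are the following. For curves with good reduction, a small
part of the spectrum is expected to come from cusp forms over the residue field
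\cite{BK2,BKPW}. For curves over $O/\vp^2$, Braverman, Kazhdan and Polishchuk \cite{BKP1}
construct eigenfunctions in rank $2$ from Higgs bundles on the reduced curve, and Wong
\cite{Wo} extends their orbit decomposition to other groups. For $\PP^1$ with
trivializations at two points, eigenvalues are attached to square-integrable
representations in \cite{BK3}. In this paper we describe a part of the spectrum which has
density one, for every $X$ and every $n$.

\subsection{Spectral curves}\label{SS:spectral}
Let $B=\bigoplus_{i=1}^nH^0(X,\omega_X^i)$. A point $b\in B$ defines a spectral curve
$\pi:\Sigma_b\to X$ in $T^*X$, with tautological one-form $\lambda$. Let $\Bsm\subset B$
be the set where $\Sigma_b$ is smooth; it is then geometrically connected of genus $d$.
Let $M$ be the set of Higgs bundles $(E,\phi)$ over $F$ whose characteristic polynomial
$h(E,\phi)$ lies in $\Bsm$. By \cite{Hi,BNR}, $M$ is an $F$-analytic manifold, the map
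$h:M\to\Bsm$ is a proper submersion, and $L\mapsto(\pi_*L,\lambda)$ identifies
$h^{-1}(b)$ with the compact group
$$
P_b=\Pic(\Sigma_b)/(\pi^*N)^{\ZZ}.
$$
We write $P_b$ additively and use the same letter for a divisor and its class.

Higgs fields are covectors on $\Bun$, so $M$ carries a Liouville form $\theta$, and
$d\theta$ is symplectic. The logarithm $P_b\to H^1(\Sigma_b,\cO)$ and Serre duality define
a homomorphism
$$
S_b:P_b\to F,\qquad S_b(L)=\langle\lambda,\log L\rangle .
$$
This is the $p$-adic abelian integral of $\lambda$. It is analytic in $(b,L)$, and
$dS_b=\theta|_{P_b}$.

Assume that $\pi$ is \'etale over a closed point $x$. Let $\cD^k_b(x)$ be the set of
subschemes $D\subset\pi^{-1}(x)$ of degree $k$ over $F(x)$. Let $t$ be an \'etale coordinate
at $x$ and let $\lambda_1,\dots,\lambda_n$ be the values of $\lambda/dt$ on the geometric
fibre. Set
$$
\Delta(D)=\Bigl|N_{F(x)/F}\prod_{i\in D,\ j\notin D}(\lambda_i-\lambda_j)\Bigr|,
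\qquad r=k(n-k)\deg x .
$$
Closed points of a given degree form an $F$-analytic manifold, and $D$ deforms uniquely
with $(b,x)$. We usually keep the letter $D$ for this deformation.

\subsection{The main result}
Set $\hbar=\vp^m$. To a compact open set $\Omega\subset M$ and a large $m$ we attach in
Section~\ref{S:micro} a finite-dimensional subspace $V_m(\Omega)\subset\cS$. It is spanned
by the plane waves, in charts of $\Bun$, whose frequencies lie in $\hbar^{-1}\Omega$.

\begin{Thm}\label{T:main}
Every $b_0\in\Bsm$ has a compact open neighbourhood $K$ with the following property. There
exist open subgroups $P_b^0\subset P_b$ $(b\in K)$ of constant index, and roots of unity
$\gamma(D)$ for $D\in\cD^k_b(x)$, locally constant in $(b,x,D)$ and of order dividing
$8[P_b:P^0_b]$, such that the following holds for all sufficiently large even $m$.
\begin{enumerate}
\item Let $b\in K$ and let $\chi$ be a character of $P_b$ such that
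\begin{equation}\label{E:BS}
\chi(L)=\psi(S_b(L)/\hbar)\qquad\text{for all }L\in P_b^0 .
\end{equation}
To these data one can attach a non-zero $f_{b,\chi}\in V_m(h^{-1}K)$ which is an
eigenvector of $H^k_x$ for all $k$ and all closed points $x\in X$.
\item If $\Sigma_b$ is \'etale over $x$ and $m\geq m(b,x)$, then the eigenvalue of $H^k_x$
on $f_{b,\chi}$ is equal to
\begin{equation}\label{E:eigen}
|\hbar|^{r/2}\sum_{D\in\cD^k_b(x)}\frac{\gamma(D)\,\chi(D)}{\Delta(D)^{1/2}} .
\end{equation}
The function $m(b,x)$ is locally bounded on the set of such pairs $(b,x)$.
\item There is a partition of $K$ into balls, depending on $m$, such that if we choose one
$b$ in each ball, then the vectors $f_{b,\chi}$ form a basis of $V_m(h^{-1}K)$. Their
systems of eigenvalues are pairwise distinct, and their number is $q^{md}\vol(h^{-1}K)$,
where $\vol$ is the symplectic volume.
\end{enumerate}
\end{Thm}

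The next theorem explains in which sense these eigenvectors have density one. Let
$U\simeq O^d$ be a ball in the moduli space of stable bundles, carrying a universal family.
The half-densities on $U$ which are constant modulo $\vp^m$ form a space of dimension
$q^{md}$, which maps to $\cS$.

\begin{Thm}\label{T:density}
As $m\to\infty$, this space contains a subspace of dimension $(1-o(1))q^{md}$ which is
mapped injectively into the linear span of the eigenvectors of Theorem~\ref{T:main}.
\end{Thm}

\noindent{\bf Remarks.}

\noindent
1. By Lichtenbaum's duality \cite{Li}, characters of $P_b$ are the same as classes
$\alpha\in H^2_{\text{\'et}}(\Sigma_b,\mathbb G_m)$ orthogonal to $\pi^*N$. The value of
$\chi$ at a closed point $y$ is the exponential of the local invariant of $\alpha(y)$. So
the parameters are Galois-cohomological data on spectral curves. Formula \eqref{E:eigen} is
the analog of the trace of Frobenius on the $k$-th exterior power of an induced local
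system, and \eqref{E:BS} plays the role of the reality condition on opers.

\smallskip\noindent
2. The factors $\gamma(D)$ do not depend on $m$ or $\chi$. They are built from Weil
indices, and are the counterpart of the Maslov correction.

\smallskip\noindent
3. The Hecke operators and the vectors \eqref{E:vector} below are defined over
$\QQ^{\mathrm{ab}}$. Hence all the eigenvalues of $f_{b,\chi}$, including those not covered
by (2), are cyclotomic numbers.

\smallskip\noindent
4. The basis in (3) is orthogonal for a positive definite regularization of the
$L^2$-product (Section~\ref{SS:form}). We neither use nor prove the conjecture that $\cS$
maps to $L^2$ (see \cite{BK2,KP}). Multiplicity one is proved in $V_m(h^{-1}K)$, not in all
of $\cS$. We do not treat singular spectral curves, or the fields of positive characteristic
considered in \cite{BK1}.

\subsection{The idea of the proof}
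In the classical limit, Hecke operators are sums of translations along the groups $P_b$.
Since the $p$-adic stationary phase formula is exact, one expects exact eigenvectors
attached to characters of $P_b$. There are two difficulties. First, $P_b$ contains Higgs
bundles whose underlying bundle is unstable, so we must work on the stack. There $\cS$ is a
space of coinvariants, and it is not clear that a given vector is non-zero. Second, the
stationary phase estimates are not uniform in $\deg x$, while we need one vector which works
for all $x$.

Both difficulties are resolved in Section~\ref{S:packets} by passing to an arithmetic
surface and using the irreducibility of $\Sigma_b$. The decomposition of functions according
to Higgs fields used there extends the one of \cite{BKP1}. It is modelled on the theory of
strata and their intertwining for $p$-adic groups \cite{Ho,MP}, which we combine with
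Langton's algorithm \cite{Lan}. Section~\ref{S:micro} contains the local analysis, and the
two theorems are proved in Section~\ref{S:eigen}.

\section{Some microlocal analysis on the stack of bundles}\label{S:micro}

\subsection{The Schwartz space}
We recall the definition from \cite{GK,BK2,BKP2}. The stack $\Bun$ is a union of open
substacks $Y/GL_l$ with $Y$ smooth, and $\cS$ is the direct limit of the corresponding
spaces of $GL_l(F)$-coinvariants. We use the following equivalent description. A
{\it chart} is a submersion $e:U\to\Bun(F)$ from an $F$-analytic manifold; locally it is a
map to $Y(F)$ transversal to the orbits. A {\it twisted measure} on $U$ is a locally
constant compactly supported section $\mu$ of $|\omega_U|\otimes e^*|\omega_{\Bun}|^{-1/2}$.
The space $\cS$ is generated by elements $e_!\mu$, linear in $\mu$. The relations are
$e'_!\mu=e_!(s_!\mu)$ for submersions $s$ with $e'\simeq e\circ s$, where $s_!$ is
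integration along the fibres.

If $U$ is \'etale over $\Bun(F)$, or is open in the moduli space of stable bundles, then a
twisted measure is the same as a half-density.

\subsection{Hecke operators}\label{SS:hecke}
Let $\Hk=\Hk^k_x$ be the stack of pairs $E'\subset E$ with $E/E'\simeq F(x)^k$. The maps
$\pr,\pr':\Hk\to\Bun$ sending a pair to $E$ and to $E'$ are smooth and proper of relative
dimension $r$. Set $Q=E/E'$ and $J=\ker(E_x\to Q)$. The relative tangent spaces are
$$
T_{\pr}=\Hom(J,Q),\qquad T_{\pr'}=\Hom(Q\otimes\omega_{X,x},J).
$$
The covector $dt$ and the trace to $F$ put them in duality. Therefore
\begin{equation}\label{E:critical}
\omega_{\Hk}^{\otimes2}\simeq\pr^*\omega_{\Bun}\otimes\pr'^*\omega_{\Bun}.
\end{equation}
Thus $H^k_x=\pr'_!\pr^*$ and its transpose $H_x^{k*}=\pr_!\pr'^*$ act on $\cS$. Up to
normalization, the $H^k_x$ are the operators of \cite{BK1,EFK1} for the fundamental
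coweights. A change of $t$ multiplies $H^k_x$ and \eqref{E:eigen} by the same positive
number. Operators at distinct points commute by Fubini's theorem.

Let $\phi$ be a Higgs field on $E$ and let $\bar\phi\in\Hom(J,Q)$ be induced by $\phi/dt$.
By the residue formula for the Serre pairing, the restriction of the covector $\pr^*\phi$ to
$T_{\pr'}$ is $\pm\bar\phi$. It vanishes if and only if $\phi$ preserves $E'$, and then
\begin{equation}\label{E:conormal}
\pr^*\phi=\pr'^*(\phi|_{E'}).
\end{equation}
If $(E,\phi)=(\pi_*L,\lambda)$ and $\pi$ is \'etale over $x$, the invariant $E'$ are the
bundles $\pi_*L(-D)$ with $D\in\cD^k_b(x)$. By \eqref{E:conormal}, the translation
$z\mapsto z-D$ of $M$ (with $x$ fixed and $b$ varying) preserves $\theta$.

\subsection{Microlocalization}
The following is a semiclassical form of the calculus of \cite{He}. Let $U$ be an
$F$-analytic manifold of dimension $a$. A {\it box} in $T^*U$ is a set
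$\Theta=U_1\times(\xi+\vp^cO^a)$, where $U_1$ is a coordinate ball. Let $A_m(\Theta)$ be the
space of functions $f$ supported on $U_1$ such that
$$
f(v+\vp^{m-c}w)=\psi(\vp^{-c}\xi\cdot w)f(v)\qquad(w\in O^a).
$$
For large $m$ it is spanned by the plane waves $1_{U_1}(v)\psi(\xi'\cdot v/\hbar)$ with
$\xi'\in\xi+\vp^cO^a$. For any compact open $\Theta\subset T^*U$ we define $A_m(\Theta)$ by
summing over a partition into boxes. The same definition applies to twisted measures.

{\it All statements about $A_m$ and $V_m(\Omega)$ are made for $m$ larger than a bound which
depends on the sets and maps involved.} This bound is uniform in compact analytic families.
Taylor's formula and orthogonality of characters give the following.

\smallskip
(A1) $A_m(\Theta)$ does not depend on the partition or on the coordinates. Its dimension is
$q^{ma}\vol(\Theta)$. Disjoint sets give orthogonal spaces.

(A2) If $S$ is analytic on $U_1$ and the graph of $dS$ lies in $\Theta$, then
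$1_{U_1}\psi(S/\hbar)\in A_m(\Theta)$. If $s:U'\to U$ is a submersion, $U'$ is compact and
$s^*\Theta\subset\Theta'$, then $s^*A_m(\Theta)\subset A_m(\Theta')$.

(A3) For a submersion $s$ we have $s_!A_m(\Theta')=A_m(s_*\Theta')$, where
$$
s_*\Theta'=\{(s(v),\xi):(v,s^*\xi)\in\Theta'\}.
$$

For a chart $e$ we define $e_*\Theta$ by the same formula. It is a set of isomorphism
classes of Higgs bundles.

\begin{Lem}\label{L:welldef}
Let $e,e'$ be charts. If $e_*\Theta\subset e'_*\Theta'$ then
$e_!A_m(\Theta)\subset e'_!A_m(\Theta')$. In particular, $e_!A_m(\Theta)=0$ if $e_*\Theta$
is empty.
\end{Lem}
\begin{proof}
By compactness we may replace $\Theta$ by a small neighbourhood of one of its points
$(v,\xi)$. Suppose first that $\xi=e^*\phi$. Let $s,s'$ be the projections of
$U\times_{\Bun}U'$. By assumption, at some point over $v$ we have $s^*\xi=s'^*\xi'$ with
$\xi'\in\Theta'$. If $\Theta''$ is a small neighbourhood of this covector, then
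$s_*\Theta''$ is a neighbourhood of $(v,\xi)$ and $s'_*\Theta''\subset\Theta'$. Now use (A3)
and $e_!s_!=e'_!s'_!$.

If $\xi$ does not vanish on $\ker de$, argue in the same way at the diagonal point of
$U\times_{\Bun}U$. This time $s^*\xi$ does not vanish on $\ker ds'$, so $s'_*\Theta''$ is
empty.
\end{proof}

The covectors which come from $\Bun$ form a closed subset of $T^*U$, which is smooth over
the stack of Higgs bundles. Hence every compact open $\Omega\subset M$ has the form
$e_*\Theta$, and we set
$$
V_m(\Omega)=e_!A_m(\Theta).
$$
By the lemma this is well defined for large $m$. We have
$V_m(\Omega\cup\Omega')=V_m(\Omega)+V_m(\Omega')$ and $V_{m+j}(\vp^j\Omega)=V_m(\Omega)$,
where $\vp^j$ acts by scaling $\phi$.

\subsection{Local terms of Hecke operators}
Let $z=(b,L)\in M$ and assume that $\Sigma_b$ is \'etale over $x$. Choose a chart
$e:U\to\Bun(F)$ and a covector $(v_0,\xi_0)$ over $z$. Let $Z=U\times_{\Bun}\Hk$, with its
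projection $\pr:Z\to U$ and the chart $e':Z\to\Bun(F)$ given by $E'$. For
$D\in\cD^k_b(x)$ let $Z_D$ be a small compact open neighbourhood of $(v_0,\pi_*L(-D))$. Then
let $\Theta$ be a sufficiently small box around $(v_0,\xi_0)$, and let $\Omega=e_*\Theta$.
For $\mu\in A_m(\Theta)$ set
$$
H_D\mu=e'_!(1_{Z_D}\cdot\pr^*\mu).
$$
We define $H_D^*$ in the same way, using $H_x^{k*}$ and $L(D)$.

\begin{Lem}\label{L:local}
The following statements hold uniformly for $x$ in a small ball $W$.
\begin{enumerate}
\item $H^k_xe_!\mu=\sum_DH_D\mu$ and $H_D\mu\in V_m(\Omega-D)$. The same is true for the
transposes, with $\Omega+D$.
\item $H_D^*H_D\mu=|\hbar|^r\Delta(D)^{-1}e_!\mu$.
\item Let $k=1$, so that $D$ is a point $y$. There is a function $\varphi_m$, which depends
only on $(b,y,m)$ and serves for all nearby $b$, such that
$$
H_y\mu=\int_W\varphi_m(x-x')\,H^1_{x'}e_!\mu\,dx'.
$$
The same is true for the transposes, with $\overline{\varphi_m}$ in place of $\varphi_m$.
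\end{enumerate}
\end{Lem}
\begin{proof}
A covector $\pr^*\xi$ is a pull-back under $e'$ exactly when $\xi=e^*\phi$ and $\phi$
preserves $E'$. So (1) follows from (A2), \eqref{E:conormal} and Lemma~\ref{L:welldef}.

Let us prove (2). The left hand side is computed on a small open set in the manifold of
chains $E_v\supset E'\subset E''$. Choose coordinates $(v,s,s')$ on it, where $s$ describes
$E'$, $s'$ describes $E''$, and $s'=0$ means $E''=E_v$. Since $e$ is a submersion, the family
$E''$ is induced by an analytic map $w(v,s,s')\in U$ with $w(v,s,0)=v$. In the coordinates
$(w,s,s')$ we have $v=w+\sum_i s'_iG_i(w,s,s')$. So the plane wave with frequency
$\xi/\hbar$ is sent to
$$
\psi(\xi\cdot w/\hbar)\int\psi\Bigl(\hbar^{-1}\sum_i s'_i\;\xi\cdot G_i\Bigr)\,ds\,ds'.
$$
Here the measure has a locally constant compactly supported density. Along $s'=0$ it is the
self-dual measure on $T_{\pr}\oplus T_{\pr'}$ times the cut-off functions.

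For $(w,\xi,s')=(v_0,\xi_0,0)$ the vector $(\xi\cdot G_i)$ is $\pm\bar\phi$. Its derivative
with respect to $s$ at the point $\pi_*L(-D)$ is, up to sign, the commutator with $\phi/dt$ on
$\Hom(J,Q)$. The determinant of this map has absolute value $\Delta(D)$. So we may replace
$s$ by the variables $s''_i=\xi\cdot G_i$. Now (2) follows from the identity
$$
\int\psi(s'\cdot s''/\hbar)\,\alpha(s',s'')\,ds'\,ds''=|\hbar|^r\alpha(0,0),
$$
valid for a fixed Schwartz function $\alpha$ and large $m$.

For (3), let $x'$ vary in $W$. The function $x'\mapsto H^1_{x'}e_!\mu$ is a push-forward
under a submersion to $\Bun(F)\times W$. In particular it is locally constant, and the proof
of (1) applies to it. On the family of modifications, $\pr^*\phi$ is the pull-back of a pair
$(\phi|_{E'},\xi_y)$ with $\xi_y\in T^*W$. We find $\xi_y$ by moving $y$ with $L$ fixed:
$$
\xi_y=d_{x'}S_b(y)=\pm\tr_{F(x)/F}\lambda(y).
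$$
These covectors are distinct for distinct $y$ over $x$. Choose disjoint balls $\Xi_y$ around
them. The term corresponding to $y$ lies in $\cS\otimes A_m(W\times\Xi_y)$. So we may take for
$\varphi_m$ the inverse Fourier transform of the characteristic function of
$\hbar^{-1}\Xi_y$. For the transposes, $\xi_y$ is replaced by $-\xi_y$.
\end{proof}

\section{Packets on an arithmetic surface}\label{S:packets}

In this section we show that suitable spaces $V_m(h^{-1}K)$ are stable under all Hecke
operators, and we construct a Hermitian form on them.

\subsection{Integral models}\label{SS:models}
Fix a regular flat projective model $\cX$ of $X$ over $O$, and extend $N$ to it. Let $\omega$
be its relative dualizing sheaf and set $\cX_c=\cX\otimes O/\vp^c$. We call the generic
points $\zeta$ of $\cX_1$ {\it vertical points}. Reflexive sheaves on $\cX$ are locally
free. So a vector bundle $\cE$ on $\cX$ is the same as a bundle $E$ on $X$ with a lattice at
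every vertical point. A section of a vector bundle on $\cX_c$ is determined by its germs at
the vertical points.

For a smooth algebraic stack $\cY$ over $O$, the integral structure on $\omega_{\cY}$ defines
a {\it canonical measure} on $\cY(O)$. The points with a given reduction $y\in\cY(O/\vp^m)$
have mass $q^{-m\dim\cY}/\#\operatorname{Aut}(y)$.

Let $\cB$ be the smooth $O$-stack of rank $n$ bundles on $\cX$. The map $\cB(O)\to\Bun(F)$ is
\'etale and surjective. Let $C_m$ be the space of finitely supported functions on
$\cB(O/\vp^m)$ and let $C=\bigcup C_m$. The canonical measure turns functions into
half-densities, so we get a surjection $\iota:C\to\cS$ (cf.\ \cite{BKPW}).

We need other models as well. Let $\fc\subset\vp\End\cE$ be a locally free subsheaf with
$\fc^2\subset\vp^c\fc$, where $c\geq1$. The invertible elements $1+\nu$, $\nu\in\fc$, form a
smooth affine group scheme over $\cX$, which is open in the total space of $\fc$. The stack
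$\cB_\fc$ of its torsors is algebraic by \cite{HR}, and it is smooth over $O$ since $H^2$
vanishes on a curve. Over $\cX_c$ the group scheme is the vector group $\fc/\vp^c\fc$. Hence
the special fibre of $\cB_\fc$ is irreducible, $\cB_\fc(O)$ is compact, and its canonical
measure projects to a Haar measure on $H^1(\cX_c,\fc)$.

\subsection{Strata and packets}
A {\it stratum of precision $c$} is a Higgs bundle $\sigma=(\cE_c,\phi)$ on $\cX_c$, where
$\phi\in H^0(\cX_c,\End\cE_c\otimes\omega)$. We allow $c=0$. We write $h(\sigma)$ for the
characteristic polynomial of $\phi$.

Let $m\geq\max(2c,1)$, let $\cE$ be a lift of $\cE_c$ to $\cX$, and set
$\fa=\vp^{m-c}\End\cE$. The {\it ball} $\BB=\cB_\fa(O)$ is the groupoid of bundles with a
{\it framing}, that is, an isomorphism with $\cE$ over $\cX_{m-c}$. Over $\cX_m$ a framed
bundle differs from $\cE$ by a class $\eta\in H^1(\cX_c,\End\cE)$. Consider the function
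$$
\Psi=\psi(\vp^{-c}\langle\phi,\eta\rangle)
$$
on $\BB$. Its sum over all framings is an element of $C_m$, which we call a {\it packet} of
level $m$ and type $\sigma$. Let $C_m(\sigma)$ be the span of these packets and set
$V_m(\sigma)=\iota C_m(\sigma)$. We shall use two properties.

\smallskip
(P1) Every $u\in C_m$ is a linear combination of those packets of level $m$ and precision $c$
which are not orthogonal to $u$ in $L^2(\cB(O))$. Indeed, by Serre duality the functions
$\Psi$ are all the characters of $H^1(\cX_c,\End\cE)$, so it suffices to take the Fourier
expansion of $u$ on each ball.

\smallskip
(P2) Let $c\geq1$. Let $e:\mathcal U\to\cB$ be a smooth map from an $O$-scheme with \'etale
coordinates, and let $v_0\in\mathcal U(O/\vp^c)$ lie over $\cE_c$. Let $\Theta_\sigma$ be the
box of covectors congruent to $(v_0,e^*\phi)$ modulo $\vp^c$. Then
$C_m(\sigma)=e_!A_m(\Theta_\sigma)$. Indeed, $A_m(\Theta_\sigma)$ has one basis vector for
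each coordinate ball of radius $|\vp^{m-c}|$. Such a ball is the set of $O$-points of a
dilatation of $\mathcal U$, which maps smoothly to $\cB_\fa$. On it $\eta$ is the
Kodaira--Spencer map, which is linear and surjective, and the basis vector is the pull-back of
$\Psi$.

\smallskip
By smoothness of $e$, the set $e_*\Theta_\sigma$ consists of the Higgs bundles on $X$ which
have an extension to $\cX$ reducing to $\sigma$.

\subsection{Intertwining}
Consider two packets with data $(\BB_i,\Psi_i,\phi_i,m_i,c_i)$, $i=1,2$. Assume that
$c=\max(c_1,c_2)\geq1$ and $m_i-c_i\geq c$. Let $\cZ$ be the groupoid of triples
$(\cE_1,\cE_2,\kappa)$, where $\cE_i\in\BB_i$ and $\kappa:E_2\to E_1$ is an isomorphism on
$X$. We also allow the variant in which $\kappa$ is a point of $\Hk^k_x$. In both cases the
product of the two canonical half-densities is a measure on $\cZ$; in the second case this
uses \eqref{E:critical}.

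A {\it cell} of $\cZ$ is a class of triples which are isomorphic to each other, compatibly
with the framings, \'etale locally on $\cX$. For a given triple set
$\fa_i=\vp^{m_i-c_i}\End\cE_i$ and $\fc=\fa_1\cap\kappa\fa_2\kappa^{-1}$. From now on we omit
$\kappa$ from such formulas.

\begin{Lem}\label{L:inter}
The cells are open and compact. If the integral of $\Psi_1\overline\Psi_2$ over the cell of a
triple is not zero, then for every vertical point $\zeta$
\begin{equation}\label{E:inter}
\tr\bigl((\vp^{-m_1}\phi_1-\vp^{-m_2}\phi_2)\nu\bigr)\in\omega_\zeta
\qquad\text{for all }\nu\in\fc_\zeta .
\end{equation}
\end{Lem}
\begin{proof}
The sheaf $\fc$ is reflexive, hence locally free, and $\fc^2\subset\vp^c\fc$. The local
automorphisms of the triple are the invertible sections of $1+\fc$. So twisting identifies
the cell with $\cB_\fc(O)$. The generic fibre of $\cB_\fc$ is $\Bun$, respectively $\Hk$.
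Both $\cB_\fc(O)$ and $\cZ$ are \'etale over the $F$-points of this stack, so the cell is
open.

The measure on the cell is defined by an isomorphism, over $F$, between
$\omega_{\cB_\fc}^{\otimes2}$ and the product of the two pull-backs of $\omega_\cB$. Since the
special fibre is irreducible, this isomorphism is a power of $\vp$ times an integral one. Thus
the measure is a multiple of the canonical measure. Up to a constant,
$\Psi_1\overline\Psi_2$ is the character of $H^1(\cX_c,\fc)$ induced by the homomorphism
$\fc/\vp^c\fc\to\vp^{-c}\omega/\omega$ which appears in \eqref{E:inter}. If the integral is
not zero, this character is trivial, and the homomorphism vanishes by Serre duality.
\end{proof}

Let $\sigma$ have precision $c\geq2$, and let $\cF\subset\cE/\vp$ be a $\phi$-invariant
subsheaf such that the quotient has no sections with finite support. The preimage
$\cE'\subset\cE$ of $\cF$ is a vector bundle, and local lifts of $\phi$ preserve it. We get a
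stratum $\sigma_\cF=(\cE'/\vp^{c-1},\phi)$ of precision $c-1$, with
$h(\sigma_\cF)\equiv h(\sigma)$.

\begin{Cor}\label{C:moves}
Let $\sigma$ have precision $c\geq1$ and let $m\geq2c$.
\begin{enumerate}
\item If $c\leq c'\leq m/2$, then $C_m(\sigma)=\sum C_m(\sigma')$, where $\sigma'$ runs over
the strata of precision $c'$ which reduce to $\sigma$.
\item For every $x$ and $k$, the operators $H^k_x$ and $H^{k*}_x$ map $V_m(\sigma)$ to
$\sum V_m(\sigma')$, where $\sigma'$ has precision $c$ and $h(\sigma')=h(\sigma)$.
\item For $c\geq 2$ and $\cF$ as above, $V_m(\sigma)\subset V_m(\sigma_\cF)$.
\end{enumerate}
\end{Cor}
\begin{proof}
The $L^2$-product of two packets is an integral over cells on which $\cE_2=\cE_1$. If both
levels are $m$, then \eqref{E:inter} says that $\phi_1\equiv\phi_2$ modulo
$\vp^{\min(c_1,c_2)}$. Together with (P1) this gives (1).

Let $u_1$ be a packet of type $\sigma$. In case (2) we lift the Hecke operator to $C$ by
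keeping the lattices at the vertical points unchanged, and we let $u$ be the image of $u_1$.
In case (3) we let $u$ be the push-forward of the half-density $\Psi_1$ under the map
$\BB_1\to\cB(O)$, $\cE\mapsto\cE'$; then $\iota u=\iota u_1$. In both cases the product of $u$
with a packet $u_2$ is an integral over a union of cells. On these cells, at every vertical
point, $\phi_1$ preserves $\cE_2$ and $\vp^\delta\End\cE_2\subset\End\cE_1$, where $\delta=0$
in case (2) and $\delta=1$ in case (3).

Suppose that this product is not zero. If $m_2>m$ and $c_2=1$, then
$\fc_\zeta=\fa_{2,\zeta}$ and \eqref{E:inter} gives $\phi_2=0$, so that $u_2\in C_{m_2-1}$. By
(P1) and descending induction we get $u\in C_m$. Now take $m_2=m$ and $c_2=c-\delta$. Again
$\fc_\zeta=\fa_{2,\zeta}$, and \eqref{E:inter} says that $\phi_2\equiv\phi_1$ modulo
$\vp^{c-\delta}\End\cE_2$ at the vertical points. By (P1) this proves (2) and (3).
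\end{proof}

Note that the bound on $m$ in the corollary depends only on the precision. Let $b_0\in\Bsm$
lie in the lattice $B_O=\bigoplus H^0(\cX,\omega^i)$, and set $K_c=b_0+\vp^cB_O$.

\begin{Prop}\label{P:stable}
For $c$ large enough, and then for $m$ large enough, the space $V_m(h^{-1}K_c)$ is stable
under $H^k_x$ for all $k$ and all closed points $x$.
\end{Prop}
\begin{proof}
Consider the sum of $V_m(\sigma)$ over all $\sigma$ of precision $c$ with
$h(\sigma)\equiv b_0$. It is Hecke stable by Corollary~\ref{C:moves}(2). We shall show that a
fixed finite set of $\sigma$ gives the whole sum, for all $m\geq4c$. This is enough: a Higgs
field with integral characteristic polynomial preserves a lattice, so the sets
$e_*\Theta_\sigma$ form an open cover of the compact set $h^{-1}K_c$, and by (P2) the sum is
then equal to $V_m(h^{-1}K_c)$.

Let us first choose $c$. Two sections of an ample bundle without common zeros give a finite
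flat map $\rho:\cX\to\PP^1_O$. By the primitive element theorem, for large $j$ there are
sections $s_0$ of $\rho^*\cO(j)$ and $s_1$ of $\rho^*\cO(j)\otimes\omega^{-1}$ such that
$s_0+s_1\lambda$ generates $F(\Sigma_{b_0})$ over $F(\PP^1)$. Its characteristic polynomial
$\Pi$ is irreducible and has coefficients in the modules $H^0(\PP^1_O,\cO(ij))$. By
compactness, for large $c$ it has no factorization modulo $\vp^c$ into monic polynomials of
the same kind. We fix such a $c$, with $K_c\subset\Bsm$. If $h(\sigma)\equiv b_0$, then the
characteristic polynomial of $s_0+s_1\phi$ on $\rho_*\cE_c$ is the reduction of $\Pi$, by
transitivity of norms.

Define the rank and the slope of a sheaf on $\cX_1$ by applying $\rho_*$. For a stratum
$\sigma$ let $\cF\subset\cE/\vp$ be the maximal $\phi$-invariant subsheaf of maximal slope.
Let $\beta(\sigma)$ be the pair (slope, rank) of $\cF$, with the lexicographic order. We claim
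that if $\cF\neq\cE/\vp$, then $V_m(\sigma)$ lies in a sum of spaces $V_m(\sigma')$ of the
same kind with $\beta(\sigma')<\beta(\sigma)$.

By Corollary~\ref{C:moves}(1) we may start from a stratum of precision $2c$. Following
Langton, set $\cE^{0}=\cE$ and let $\cE^{i+1}\subset\cE^{i}$ be the preimage of the
corresponding subsheaf $\cF^{i}$. Set $\cQ^{i}=\cE^{i}/\cE^{i+1}$. We have exact sequences of
Higgs sheaves
$$
0\to\cQ^{i}\xrightarrow{\ \vp\ }\cE^{i+1}/\vp\to\cF^{i}\to0 .
$$
All non-zero invariant subsheaves of $\cQ^i$ have smaller slope than $\cF^i$. So $\beta$ does
not increase, and if it stays the same then $\cF^{i+1}\to\cF^{i}$ is an isomorphism. In that
case $\vp:\cQ^{i}\to\cQ^{i+1}$ is an isomorphism as well.

Suppose that $\beta$ is the same for $\cE^0,\dots,\cE^{c-1}$. Then $\cE/\cE^{c}$ is a
$\phi$-equivariant quotient of $\cE/\vp^c$ which is flat over $O/\vp^c$. Its direct image under
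$\rho$ is a vector bundle whose rank is neither zero nor maximal. So $\Pi$ factors modulo
$\vp^c$, a contradiction. Hence $\beta$ drops while the precision is still at least $c$, and
the claim follows from parts (3) and (1) of Corollary~\ref{C:moves}.

After twisting by $N$ we may assume that $\deg E$ lies in a fixed finite set. The values of
$\beta$ are then well ordered, so we only need the strata which are semistable modulo $\vp$.
For these write $\rho_*\cE/\vp=\bigoplus\cO(a_i)$ with $a_1\geq a_2\geq\dots$. The module
structure and the Higgs field are actions on this bundle of the two fixed bundles $\rho_*\cO$
and $\rho_*\omega^{-1}$. A large gap $a_i-a_{i+1}$ would therefore give a destabilizing
invariant subsheaf. So the $a_i$ are bounded. Since the residue field is finite, there are
finitely many such Higgs bundles on $\cX_1$, and each has finitely many lifts to $\cX_c$.
\end{proof}

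\subsection{The Hermitian form}\label{SS:form}
We call a stratum of precision $c$ {\it elliptic} if $h(\sigma)$ is not a product of two monic
polynomials of positive degree with coefficients in the groups $H^0(\cX_c,\omega^i)$. These
groups are finite, with inverse limit $H^0(\cX,\omega^i)$. Hence a Higgs bundle on $\cX$ with
smooth spectral curve over $F$ has elliptic reduction for all large $c$.

\begin{Lem}\label{L:noinv}
Let $\sigma=(\cE/\vp^c,\phi)$ be elliptic. Let $\varrho:\cX'\to\cX$ be a composition of
blow-ups of closed points, let $\omega'$ be the dualizing sheaf of $\cX'$, and let
$\cE'\subset\varrho^*\cE$ be a proper non-zero subbundle. Then the map
$\cE'\to(\varrho^*\cE/\cE')\otimes\omega'$ over $\cX'_c$ induced by $\phi$ is not zero.
\end{Lem}
\begin{proof}
We have $\omega'=\varrho^*\omega(Y)$, where $Y$ is effective and $R\varrho_*\cO(Y)=\cO$. Let
$\cA$ be the image of $\cO_{\cX'}$ in $\cO(Y)/\vp^c$; it is a quotient ring of $\cO_{\cX'_c}$.
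The composition
$$
\cO_{\cX_c}\to\varrho_*\cA\hookrightarrow\varrho_*(\cO(Y)/\vp^c)
$$
is an isomorphism, so $\varrho_*\cA=\cO_{\cX_c}$. If the map in question is zero, then $\phi$
preserves $\cE'\otimes\cA$. Then $h(\sigma)$ factors with coefficients in
$H^0(\varrho^*\omega^i\otimes\cA)=H^0(\cX_c,\omega^i)$, a contradiction.
\end{proof}

For $l\geq0$ consider the compact groupoid $\cZ_l$ of triples $(\cE_1,\cE_2,\kappa)$, with
$\cE_i$ in given compact subsets of $\cB(O)$ and $\kappa:E_2\to E_1$ an isomorphism, such that
\begin{equation}\label{E:trunc}
\vp^l\cE_1\subset\kappa\cE_2\subset\cE_1,\qquad\kappa\cE_2\not\subset\vp\cE_1 .
\end{equation}
These conditions can be checked at the vertical points. As $l$ grows, the $\cZ_l$ exhaust a
fundamental domain for $\kappa\mapsto\vp\kappa$. For $u_1,u_2\in C$ set
$$
I_l(u_1,u_2)=\frac1{\vol(O^*)}\int_{\cZ_l}u_1\overline u_2 .
$$
This is a Hermitian form on $C$.

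\begin{Prop}\label{P:cusp}
Let $\sigma$ be elliptic, $u_1\in C_m(\sigma)$ and $u_2\in C_{m_2}$ with $m_2\geq m$. Then
$I_l(u_1,u_2)$ does not depend on $l$ for $l\geq l_0$, where $l_0$ depends only on $\sigma$, on
$m_2-m$ and on a compact set containing the support of $u_2$. For fixed $u_1$ the stable value
depends only on $\iota(u_2)$.
\end{Prop}
\begin{proof}
We may assume that $u_1$ is a packet, that $u_2$ is a packet of precision $0$, and that the
degrees agree. Consider the triples $(\cE_1,\cE_2,\kappa)$ in which $\cE_1$ is a lift of
$\cE_c$, the bundle $\cE_2$ lies in the given compact set, and $\kappa:\cE_2\to\cE_1$ is any
homomorphism not divisible by $\vp$. They form a compact groupoid. Its {\it boundary}, given by
$\det\kappa=0$, is the complement of the union of the open sets \eqref{E:trunc}.

Take a boundary point, and let $n'$ be the generic rank of $\kappa$, so that $0<n'<n$. After
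blowing up closed points, the saturation of $\kappa(E_2)$ extends to a subbundle $\cE'$. By
Lemma~\ref{L:noinv} there is a vertical point $\zeta$ of $\cX'$ at which $\phi$ does not
preserve $\cE'$ modulo $\vp^c\omega'$. Choose bases over the discrete valuation ring
$\cO_\zeta$ in which $\kappa$ is block diagonal, with blocks $\kappa'$ of size $n'$ and
$\kappa''=0$. Then some matrix entry $\phi_{ji}$ with $i\leq n'<j$ is not zero modulo
$\vp^c\omega'$.

A nearby triple is isomorphic to ours modulo a high power of $\vp$. After a change of bases
close to the identity, its $\kappa$ is again block diagonal, with $\kappa'$ almost unchanged and
$\kappa''$ divisible by a high power of $\vp$. Let $\nu$ be the elementary matrix with entry $1$
at the place $(i,j)$. If the triple is not on the boundary, then
$\kappa^{-1}\nu\kappa=\kappa'^{-1}\nu\kappa''$ is divisible by a high power of $\vp$. So
$\vp^{m-c}\nu\in\fc_\zeta$, while $\tr(\phi\nu)=\phi_{ji}$. Thus \eqref{E:inter} fails at
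$\zeta$ in a neighbourhood of our boundary point.

Finitely many such neighbourhoods cover the boundary, and their complement lies in some
$\cZ_{l_0}$. This $l_0$ depends only on the stated data. Let $\cX'$ dominate all the models
used. Since $R\varrho_*\cO=\cO$, pull-back identifies the balls for $\cX$ with balls for
$\cX'$, preserving the measures and the functions $\Psi$. So Lemma~\ref{L:inter} applies to
the cells formed on $\cX'$. Each $\cZ_l\setminus\cZ_{l_0}$ is a union of such cells, and all
of them contribute zero. This proves the first assertion.

For the second, we must show that the stable value does not change when we change the lift of
a chart from $\Bun(F)$ to $\cB(O)$. Two lifts give a twisted measure on
$\cB(O)\times_{\Bun(F)}\cB(O)$. It is a combination of uniform measures on balls $\BB_2$ which
are so small that the second lattice is determined by the framing of the first. For such a
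ball, the two lifts give two sequences of unions of cells in the same groupoid $\cZ$. Each
sequence exhausts a fundamental domain for $\vp^\ZZ$. We have just seen that only finitely many
$\vp^\ZZ$-orbits of cells contribute, so the two limits are equal.
\end{proof}

Let $\cS^{\mathrm{ell}}\subset\cS$ be the sum of all $V_m(\sigma)$ with $\sigma$ elliptic. By
the proposition and symmetry, $\lim I_l$ descends to a Hermitian form $(\ ,\ )$ on
$\cS^{\mathrm{ell}}$.

\begin{Cor}\label{C:form}
The space $\cS^{\mathrm{ell}}$ is stable under $H^k_x$ and $H^{k*}_x$, and contains every
$V_m(\Omega)$. Moreover:
\begin{enumerate}
\item $H^{k*}_x$ is adjoint to $H^k_x$.
\item If $\Omega_1\cap\Omega_2=\emptyset$, then $V_m(\Omega_1)$ is orthogonal to
$V_m(\Omega_2)$.
\item Let $e:U\to\Bun(F)$ be a ball in the moduli space of stable bundles and let
$\Omega\subset T^*U\cap M$ be compact open. Then $e_!:A_m(\Omega)\to V_m(\Omega)$ is an
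isometry for the $L^2$-product on $U$. In particular, it is an isomorphism.
\end{enumerate}
\end{Cor}
\begin{proof}
Stability follows from Corollary~\ref{C:moves}(2). For the lifts of the Hecke operators used
there we have $I_l(H^k_xu_1,u_2)=I_l(u_1,H^{k*}_xu_2)$, because both sides are the integral
over the Hecke modifications $\kappa$ satisfying \eqref{E:trunc} at the vertical points. This
gives (1).

Let $e_*\Theta\subset M$, and lift the chart $e$ to $\cB(O)$. After scaling $\Theta$ and
$\hbar$ by a fixed power of $\vp$, all the Higgs fields which occur are integral. By (P2) and
the proof of Lemma~\ref{L:welldef}, applied to $\cB(O)$, the image of $A_m(\Theta)$ in $C$ lies
in $\sum C_m(\sigma)$ for a fixed finite set of elliptic $\sigma$. So
$V_m(\Omega)\subset\cS^{\mathrm{ell}}$.

For two such charts, Proposition~\ref{P:cusp} expresses $(e_{1!}\mu_1,e_{2!}\mu_2)$ as an
integral over a compact open subset of $U_1\times_{\Bun}U_2$ which does not depend on $m$. In
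case (2) the pull-backs of $\Theta_1$ and $\Theta_2$ to this subset are disjoint, and we
conclude by (A1) and (A2). In case (3) the subset is $U\times O^*$, since a stable bundle has
only scalar automorphisms.
\end{proof}

\section{The eigenvectors}\label{S:eigen}

In this section we prove Theorems \ref{T:main} and \ref{T:density}. Until
Section~\ref{SS:density} we assume that $m$ is even. Theorem~\ref{T:main} is invariant under
scaling $\phi$ and $\hbar$ by the same even power of $\vp$, so we may assume that
$b_0\in B_O$. We shall shrink $K$ finitely many times, and at the end we take $K=K_c$ as in
Proposition~\ref{P:stable}.

\subsection{Lagrangian states}
We call $z=(b,L)\in M$ {\it good} if $\pi_*L$ is stable and the map $\pi_*$ from $P_b$ to the
moduli space of stable bundles is \'etale at $L$. Good points are open in $M$ and dense in every
$P_b$. Indeed, by \cite{Lau} a general bundle $E$ has no non-zero nilpotent Higgs field. For
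such $E$ the homogeneous map $h$ from $H^0(\End E\otimes\omega_X)$ to $B$ is finite, hence
surjective over $\overline F$. So $\pi_*$ is dominant on every component of the Picard scheme
(cf.\ \cite{BNR}), and it is generically \'etale because the dimensions are equal.

A small neighbourhood of a good point is an open subset of $T^*U$, where $U$ is a ball in the
moduli space, and it meets each $P_b$ in the graph of $dS_b$. Let $\Omega$ be a compact open
subset of this neighbourhood, and let $dL$ be the Haar probability measure on $P_b$. We regard
$$
f_{b,\Omega}=1_{\Omega\cap P_b}\cdot\psi(S_b/\hbar)\,(dL)^{1/2}
$$
as a half-density on $U$. By (A2) it lies in $A_m(\Omega)\simeq V_m(\Omega)$.

\begin{Lem}\label{L:transport}
Let $z\in M$ and $D\in\cD^k_{h(z)}(x)$. Assume that $z$ and $z-D$ are good. Then there is an
eighth root of unity $\epsilon$ such that
$$
H_Df_{b,\Omega}=\epsilon\,|\hbar|^{r/2}\Delta(D)^{-1/2}\,\psi(S_b(D)/\hbar)\,f_{b,\Omega-D}
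$$
for all small neighbourhoods $\Omega$ of $z$, all $b$ and all large even $m$. This holds, with
the same $\epsilon$, uniformly for $x$ in a small ball.
\end{Lem}
\begin{proof}
We have to integrate a function with phase $S_b\circ\pr$ along the fibres of $Z_D\to U'$, where
$U'$ is a ball in the moduli space. By Section~\ref{SS:hecke}, the derivative of the phase along
these fibres is $\pm\bar\phi$, where $\phi=dS_b$. We saw in the proof of Lemma~\ref{L:local}
that $\bar\phi$ vanishes transversally. Its zero locus is an open subset of $P_b$, which maps to
$U'$ by $L\mapsto\pi_*L(-D)$. This map is \'etale because $z-D$ is good. So each fibre has at
most one critical point, and it is non-degenerate. The critical value is
$S_b(L)=S_b(L(-D))+S_b(D)$.

By (A3), only a small neighbourhood of the critical locus contributes. By the Morse lemma with
parameters, the phase there is the critical value plus a fixed non-degenerate quadratic form.
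Since $\hbar$ is a square, Weil's formula \cite{We} shows that for large $m$ the Gauss integral
is a positive number times an eighth root of unity $\epsilon$ independent of $m$. The amplitude
is constant on a small neighbourhood. This proves the formula up to a positive factor. The two
states have the same norm, so this factor is given by Lemma~\ref{L:local}(2).
\end{proof}

\subsection{The translation operators}
We call a closed point $y\in\Sigma_{b_0}$ {\it simple} if $\pi$ is \'etale over $x=\pi(y)$ and
$F(y)=F(x)$; in other words, $y\in\cD^1_{b_0}(x)$. A general member of a sufficiently ample
linear system is reduced, avoids the ramified fibres, and has no two geometric points in the
same fibre. So simple points generate $P_{b_0}$. For the same reason their infinitesimal motions
span the Lie algebra $H^1(\Sigma_{b_0},\cO)$.

For a simple point $y$ set
$$
T_y=|\hbar|^{-r/2}\Delta(y)^{1/2}\int_W\varphi_m(x-x')H^1_{x'}\,dx',
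$$
with $\varphi_m$ as in Lemma~\ref{L:local}(3). These operators commute with each other and with
all Hecke operators. Let $V=V_m(h^{-1}K)$, with $K$ small. On $V$ each $T_y$ is a finite linear
combination of Hecke operators. By Lemma~\ref{L:local} and Corollary~\ref{C:form}(1) we have
$$
T_y^*T_y=1\ \text{ on }V,\qquad T_yV_m(\Omega)\subset V_m(\Omega-y)
\ \text{ for }\Omega\subset h^{-1}K .
$$
Since $V$ is finite-dimensional, $T_y$ is an automorphism of $V$ which preserves the Hermitian
form.

\subsection{Action variables}
Choose simple points $y_1,\dots,y_d$, not necessarily distinct, and analytic arcs $x_i(\tau_i)$
through their images in $X$. Let $y_i(\tau_i)\in\Sigma_b$ be the corresponding points. We can
do this in such a way that
$$
\alpha_b(\tau)=\sum_i\bigl(y_i(\tau_i)-y_i(0)\bigr)
$$
is a coordinate system near $0\in P_b$ for $b$ near $b_0$. Choose an analytic section $z(b)$ of
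$h$ such that $z(b_0)$ and all the $z(b_0)-y_i$ are good. Then
$(b,\tau)\mapsto z(b)+\alpha_b(\tau)$ is a coordinate system on $M$. Set
$$
\Phi(b,\tau)=S_b(\alpha_b(\tau)),\qquad a_i(b)=\partial_{\tau_i}\Phi(b,0).
$$
For fixed $\tau$, translation by $\alpha_b(\tau)$ preserves $\theta$. Therefore
$$
\theta=z^*\theta+\sum_i\partial_{\tau_i}\Phi\,d\tau_i .
$$
Since $d\theta$ is non-degenerate, $a=(a_i)$ is a coordinate system on $B$ near $b_0$, and the
symplectic measure is $|da\,d\tau|$ near $z(b_0)$.

Fix a large $j$ and let $\tau$ run over $\vp^jO^d$. By the inverse function theorem,
$P^0_b=\alpha_b(\vp^jO^d)$ is the exponential of a lattice, and so is an open subgroup of
$P_b$. Set
$$
\Omega_0=\bigcup_{b\in K}(z(b)+P_b^0),\qquad f_b=f_{b,\Omega_0},\qquad
T(\tau)=\prod_iT_{y_i(0)}^{-1}T_{y_i(\tau_i)} .
$$
The set $\Omega_0-y_i(\tau_i)$ does not depend on $\tau_i$. So Lemma~\ref{L:transport} gives
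\begin{equation}\label{E:small}
T(\tau)f_b=\psi(\Phi(b,\tau)/\hbar)\,f_b .
\end{equation}
Expanding $\Phi$ as a power series in $a$ and $\tau$, we get
$$
\Phi(b,\tau)-\Phi(b',\tau)=\sum_i\bigl(a_i(b)-a_i(b')\bigr)\,\tilde\tau_i ,
$$
where $\tilde\tau$ agrees with $\tau$ to first order. For large $j$ the map
$\tau\mapsto\tilde\tau$ is a bijection of $\vp^jO^d$. Hence the eigenvalues \eqref{E:small} for
$b$ and $b'$ agree for all $\tau$ if and only if
$$
a(b)-a(b')\in\vp^{m-j}O^d .
$$
This defines the partition of $K$ into balls in Theorem~\ref{T:main}(3). The number of balls is
$q^{md}\vol(\Omega_0)$, which is $\dim V_m(\Omega_0)$ by (A1) and Corollary~\ref{C:form}(3).
Thus the vectors $f_b$, one for each ball, form a basis of $V_m(\Omega_0)$, and the operators
$T(\tau)$ have simple joint spectrum on this space.

\subsection{The construction of $f_{b,\chi}$}
Choose a finite set $\fT$ of simple points which generates $P_{b_0}/P^0_{b_0}$. After shrinking
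$K$, the map $\ZZ^\fT\to P_b/P_b^0$ is surjective and its kernel $\cR$ does not depend on
$b\in K$. For $D\in\ZZ^\fT$ let $T_D$ be the corresponding product of the $T_y^{\pm1}$.

The sets $\Omega_0-D$, $D\in\ZZ^\fT/\cR$, form a partition of $h^{-1}K$. The operator $T_D$ maps
$V_m(\Omega_0)$ isometrically onto $V_m(\Omega_0-D)$; it is onto because the $T_y$ are
injective and permute these finitely many sets. By Corollary~\ref{C:form}, the form on $V$ is
positive definite and
\begin{equation}\label{E:blocks}
V=\bigoplus_{D\in\ZZ^\fT/\cR}T_DV_m(\Omega_0).
\end{equation}
In particular, every vector of $V$ has a well-defined component in $V_m(\Omega)$ for any
compact open $\Omega\subset h^{-1}K$.

Write $D\in\ZZ^\fT$ as a sum of elements of $\pm\fT$. For $z$ in a dense open subset of any
fibre of $h$, all the points of the corresponding chain from $z$ to $z-D$ are good. By
Lemma~\ref{L:transport}, for small neighbourhoods $\Omega$ of such $z$ we have
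\begin{equation}\label{E:chain}
T_Df_{b,\Omega}=\epsilon(z,D)\,\psi(S_b(D)/\hbar)\,f_{b,\Omega-D},
\qquad\epsilon(z,D)^8=1 .
\end{equation}

Let $D\in\cR$. Then $T_D$ preserves $V_m(\Omega_0)$ and commutes with the $T(\tau)$, so $f_b$ is
an eigenvector of $T_D$. We find the eigenvalue by applying \eqref{E:chain} to a general
$z\in\Omega_0\cap P_{b_0}$ and taking components in $V_m(\Omega-D)$. Do this for a basis of
$\cR$, and shrink $K$ so that it lies in each $h(\Omega)$. We obtain a character $\gamma_0$ of
$\cR$, of order dividing $8$ and independent of $b$ and $m$, such that
\begin{equation}\label{E:relations}
T_Df_b=\gamma_0(D)\,\psi(S_b(D)/\hbar)\,f_b\qquad(D\in\cR).
\end{equation}
Extend $\gamma_0$ to a character of $\ZZ^\fT$. Its order divides $8[P_b:P_b^0]$.

Now let $\chi$ satisfy \eqref{E:BS}, and set
\begin{equation}\label{E:vector}
f_{b,\chi}=\sum_{D\in\ZZ^\fT/\cR}\gamma_0(D)^{-1}\chi(D)^{-1}\,T_Df_b .
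\end{equation}
This is well defined by \eqref{E:relations} and non-zero by \eqref{E:blocks}. It is an
eigenvector of $T_D$ with eigenvalue $\gamma_0(D)\chi(D)$, and of $T(\tau)$ with the eigenvalue
\eqref{E:small}. For each $b$ there are $[P_b:P_b^0]$ characters $\chi$. So, taking one $b$ in
each ball, we get $\dim V=q^{md}\vol(h^{-1}K)$ eigenvectors with pairwise distinct eigenvalues.
They form an orthogonal basis of $V$.

By Proposition~\ref{P:stable}, every $H^k_x$ preserves $V$. It commutes with the operators $T_D$
and $T(\tau)$, whose joint spectrum on $V$ is simple. Hence each $f_{b,\chi}$ is an eigenvector
of every $H^k_x$. The Hecke eigenvalues determine those of the $T_y$, so they are pairwise
distinct. This proves parts (1) and (3) of Theorem~\ref{T:main}.

\subsection{End of the proof}
Fix $k$ and a pair $(b_1,x)$ such that $b_1\in K$ and $\Sigma_{b_1}$ is \'etale over $x$. For
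each $D\in\cD^k_{b_1}(x)$ choose $D^\flat\in\ZZ^\fT$ with the same class modulo $P^0_{b_1}$.
Choose $z\in\Omega_0\cap P_{b_1}$ such that $z$ and all the $z+D$ are good, and such that
\eqref{E:chain} applies to each pair $(z+D-D^\flat,-D^\flat)$. Let $\Omega$ be a small
neighbourhood of $z$ and let $b\in h(\Omega)$.

Write $\chi=\chi_0\cdot\psi(S_b/\hbar)$, where $\chi_0$ is a character of $P_b/P^0_b$. The
component of $f_{b,\chi}$ in $V_m(\Omega)$ is $f_{b,\Omega}\neq0$. By \eqref{E:vector} and
\eqref{E:chain}, its component in $V_m(\Omega+D)$ is
$$
\gamma_0(D^\flat)\chi(D^\flat)\,T_{-D^\flat}f_{b,\Omega+D-D^\flat}
=\epsilon_D\,\gamma_0(D^\flat)\,\chi_0(D)\,f_{b,\Omega+D},
$$
where $\epsilon_D^8=1$. By Lemma~\ref{L:local}(1), the component of $H^k_xf_{b,\chi}$ in
$V_m(\Omega)$ is obtained by applying $H_D$ to this vector and summing over $D$. By
Lemma~\ref{L:transport} the result is
$$
|\hbar|^{r/2}\sum_D\epsilon'_D\,\epsilon_D\,\gamma_0(D^\flat)\,
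\frac{\chi_0(D)\,\psi(S_b(D)/\hbar)}{\Delta(D)^{1/2}}\ f_{b,\Omega},
$$
where $\epsilon'_D$ is again an eighth root of unity. This gives \eqref{E:eigen} with
$$
\gamma(D)=\epsilon'_D\,\epsilon_D\,\gamma_0(D^\flat).
$$
These numbers do not depend on $m$ or $\chi$. The same numbers and the same bound on $m$ serve
in a neighbourhood of $(b_1,x)$. Partitioning the space of pairs $(b,x)$ into such
neighbourhoods, we get the functions $\gamma(D)$ and $m(b,x)$. This proves
Theorem~\ref{T:main}. \qed

\subsection{Proof of Theorem~\ref{T:density}}\label{SS:density}
The space in question is $A_m(U\times O^d)$. The covectors with singular spectral curve lie in a
proper algebraic subset of the cotangent bundle of the moduli space, so they have measure zero.
Given $\delta>0$, choose a compact open $\Omega\subset(U\times O^d)\cap M$ of volume greater than
$1-\delta$. For large $m$ the subspace $A_m(\Omega)$ has dimension greater than
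$(1-\delta)q^{md}$, and by Corollary~\ref{C:form}(3) it maps isomorphically onto $V_m(\Omega)$.

The compact set $h(\Omega)$ is covered by finitely many neighbourhoods $K$ as in
Theorem~\ref{T:main}. So for large even $m$ the space $V_m(\Omega)$ lies in the span of the
vectors $f_{b,\chi}$. For odd $m$ we use the equality $V_m(\Omega)=V_{m+1}(\vp\Omega)$. Since
$\delta$ is arbitrary, the theorem follows. \qed

\end{document}
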